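\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\bE}{\mathbf E}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PSp}{PSp}\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Embeddings of quaternionic lattice factors]{Superrigidity for embeddings of von Neumann algebras of quaternionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

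\begin{abstract}
Let $\Gamma\subset\PSp(m,1)$ and $\Lambda\subset\PSp(n,1)$ be cocompact lattices, $m,n\geq2$. We classify the embeddings of the group factor $L\Gamma$ into the amplifications of $L\Lambda$, with no assumption on the index. They all arise from embeddings of finite index subgroups of $\Gamma$ into $\Lambda$. More generally, we determine the unitary representations of $\Gamma$ with values in these factors. This is a von Neumann algebraic version of Corlette's superrigidity theorem.
\end{abstract}

\maketitle

\section*{Introduction}

Connes asked whether the von Neumann algebra $L\Gamma$ of an ICC group with property (T) determines the group \cite{Con94}. The answer is negative in general \cite{OAIa,Zho26}, but positive for lattices. Cowling and Haagerup \cite{CH89} showed that the factor of a lattice in $\PSp(n,1)$ determines $n$. Recently, OpenAI \cite{OAIb,OAIc} classified the \emph{finite index} bimodules between the factor of a property (T) lattice in characteristic zero and any other group factor. These results are the counterpart of Mostow rigidity.

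The counterpart of superrigidity is the classification of all \emph{embeddings} $L\Gamma\to L\Lambda$. Such classifications exist for certain wreath products \cite{PV21} and wreath-like products \cite{CIOS24}. For lattices there are obstructions coming from property (T) and from approximation properties \cite{CJ85,CH89}. We know of no classification, even for two lattices in the same group $\PSp(n,1)$. Embeddings of infinite index do occur, for instance from totally geodesic submanifolds, and they lie outside the scope of \cite{OAIb,OAIc}.

In this paper we solve the embedding problem for cocompact quaternionic lattices. Throughout the introduction, $\Gamma\subset\PSp(m,1)$ and $\Lambda\subset\PSp(n,1)$ are cocompact lattices with $m,n\geq2$.

\subsection*{Representations in lattice factors}

A homomorphism from $\Gamma$ to the unitary group of an amplification $(L\Lambda)^t$ amounts to a unitary representation of $\Gamma\times\Lambda$ whose restriction to $\Lambda$ is a Hilbert $L\Lambda$-module of dimension $t$.

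\begin{definition*}
A unitary representation of $\Gamma\times\Lambda$ is \emph{standard} if it has the form $\Ind_\Sigma^{\Gamma\times\Lambda}V$. Here $V$ is finite-dimensional, and $\Sigma$ contains with finite index the graph of an injective homomorphism from a finite index subgroup of $\Gamma$ to $\Lambda$.
\end{definition*}

\begin{thmalph}[see Section~\ref{sec:end}]\label{A}
Let $\cH$ be a unitary representation of $\Gamma\times\Lambda$ whose restriction to $\Lambda$ embeds into a finite multiple of $\ell^2\Lambda$. If $\cH$ has no nonzero finite-dimensional $\Gamma$-invariant subspace, then it is a finite direct sum of standard representations.
\end{thmalph}

The finite-dimensional $\Gamma$-invariant subspaces always span a direct summand, which is a sum of outer tensor products. So Theorem~\ref{A} describes all homomorphisms from $\Gamma$ to the unitary group of $(L\Lambda)^t$. We do not assume that they extend to $L\Gamma$. In higher rank such an extension is provided by character rigidity \cite{Bek07}, which fails for the hyperbolic group $\Gamma$.

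\subsection*{Embeddings}

\begin{thmalph}[see Section~\ref{sec:end}]\label{B}\leavevmode
\begin{enumerate}
\item $L\Gamma$ embeds into an amplification of $L\Lambda$ if and only if a finite index subgroup of $\Gamma$ embeds into $\Lambda$. For $m=n$, every unital embedding has finite index.
\item Let $\Lambda$ be torsion-free. A unital embedding $\theta:L\Gamma\to(L\Lambda)^t$ can exist only for $t\in\mathbb N$. For $t=1$ it is given on the canonical unitaries by
$$\theta(\lambda_\gamma)=\chi(\gamma)\,w^*\lambda_{\delta(\gamma)}w,$$
with an injective homomorphism $\delta:\Gamma\to\Lambda$, a character $\chi$ and a unitary $w\in L\Lambda$.
\item If $\Gamma$ is torsion-free, every unital endomorphism of $L\Gamma$ is an automorphism.
\end{enumerate}
\end{thmalph}

The proof exploits the endpoint of the complementary series of $\PSp(n,1)$. Its spherical function decays like $e^{-2r}$ \emph{for every} $n$. It follows that a representation $u$ of $\Gamma$ in $L\Lambda$ cannot shorten group elements. A cohomological representation with decay $e^{-r}$ shows that $u$ cannot lengthen them either. This yields spectral measures on the boundary which preserve the distances between horospheres. A smoothness argument shows that these measures commute, and their joint eigenspaces form the required system of imprimitivity.

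The use of decay rates of cohomological representations for rigidity goes back to Shalom \cite{Sha00}. Commuting boundary spectral measures are also the route to the finite index theorem in \cite{OAIb}, where lengths are calibrated by comparing lattice packing with volume growth. That comparison is not available for $m<n$, and we use no result of \cite{OAIb,OAIc}.

\subsection*{Structure of this article}
Section~\ref{sec:pre} collects known facts and proves that lengths do not decrease. Section~\ref{sec:ub} constructs uniformly bounded representations approaching the trivial one. They are used in Section~\ref{sec:len} to show that lengths are preserved. The spectral measures are constructed in Section~\ref{sec:bd}. Section~\ref{sec:com} proves that they commute and deduces the theorems.

\subsection*{Notation}
The letters $c,C$ denote positive constants which may change from line to line. Representations act on Hilbert spaces, and ``bounded'' means uniformly bounded. We fix a free ultrafilter $\cU$ on $\mathbb N$. Statements about measurable fields hold almost everywhere.

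\section{Preliminaries}\label{sec:pre}

\subsection{Quaternionic hyperbolic space}

Let $G=\PSp(m,1)=KAN$, let $M=Z_K(A)$, and give $X=G/K$ the metric with curvature in $[-4,-1]$. Write $o$ for the base point, $S$ for the boundary, $\nu$ for the $K$-invariant probability measure on $S$, and $Q=4m+2$. Put $|g|=d(o,go)$ and $\Gamma_r=\{\gamma\in\Gamma:r\leq|\gamma|<r+1\}$, so that $\#\Gamma_r\leq Ce^{Qr}$.

Let $\beta_\xi$ be the Busemann function which vanishes at $o$ and decreases towards $\xi\in S$. The horofunctions $\beta_\xi+s$, with \emph{centre} $\xi$, form the space $\cC\simeq G/MN$. It carries the invariant pairing $[\alpha,\beta]=\inf_X(\alpha+\beta)$. We have
$$[\beta_\xi+s,\beta_\eta+s']=s+s'+2\log\varrho(\xi,\eta),$$
where $\varrho\leq1$ is the visual metric. The function $\varrho^4$ is smooth.

Objects attached to $G'=\PSp(n,1)$ carry a prime, and elements of $\cC'$ are denoted by $a,b$.

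\subsection{Spherical averages}

By Kostant \cite{Kos69}, $G$ has property (T) and a positive definite spherical function $\varphi\asymp e^{-2|g|}$ which dominates all non-constant positive definite spherical functions. By Veech \cite{Vee79}, the coefficients of a bounded representation of $G$ without invariant vectors vanish at infinity. In particular, an $A$-invariant vector in a unitary representation is $G$-invariant. Hence every bounded measurable equivariant map from $S$ to a unitary representation of $\Gamma$ is constant.

Fix $0\leq\vartheta\in C_c^\infty(X)$ with $\sum_\gamma\vartheta(\gamma^{-1}x)=1$. For a bounded representation $\sigma$ of $\Gamma$, let $\cE^k(\sigma)$ be the space of equivariant $k$-forms on $X$ with $\|\omega\|^2=\int\vartheta\|\omega(x)\|^2dx<\infty$. Then $\cE^0(\sigma)$ is the $K$-fixed part of the induced representation. It contains the maps $\Psi_v=\sum_\gamma\vartheta(\gamma^{-1}\cdot)\sigma(\gamma)v$.

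Let $\mu_s$ be the mean over spheres of radius $s$. For a suitable $C$, the functions
$$m_r(\gamma)=\int_{s\geq0,\,|s-r|\leq C}\langle\mu_s\vartheta(\gamma^{-1}\cdot),\vartheta\rangle\,ds$$
satisfy $m_r\geq ce^{-Qr}1_{\Gamma_r}$. The coefficients of $\sigma(m_r)$ are integrals of coefficients of $\mu_s$ on $\cE^0(\sigma)$. This gives:

\begin{lemma}\label{avg}
If $\sigma$ has no invariant vectors, then $\sigma(m_r)\to0$ weakly. If $\sigma$ is also unitary, then $\|\sigma(m_r)\|\leq Ce^{-2r}$.
\end{lemma}

\subsection{The Green kernel on $1$-forms}

The $L^2$-spectrum of the Hodge Laplacian $\Box$ on $1$-forms on $X$ is contained in $(0,\infty)$, see \cite{Olb02}. Let $G_z$ be the kernel of $(\Box-z)^{-1}$, and put
$$\epsilon(z)=\operatorname{Re}\sqrt{(Q/2-1)^2-z}-(Q/2-1).$$

\begin{lemma}\label{green}
Locally uniformly for $z$ near $(-\infty,0]$, we have
$$\|G_z(x,y)\|\leq Ce^{-(Q-1+\epsilon(z))d(x,y)}\qquad(d(x,y)\geq1).$$
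\end{lemma}

\begin{proof}
In a radial parallel frame, $G_z$ is an $\operatorname{End}_M(T_oX)$-valued function $F$ of the distance $r$. The formula for the radial part of the Casimir operator \cite[Chapter VIII]{Kna86} gives
$$F''+QF'+(z+\kappa)F=O(e^{-r})(\|F\|+\|F'\|).$$
The left side is the expression of $z-\Box$ on $N$-invariant forms in horospherical coordinates. The operator $\kappa$ is scalar on the radial, horizontal and vertical directions.

The differentials of $e^{-Qr}$ and of the horizontal coordinates on $N$ are harmonic. So the first two scalars are $0$ and $Q-1$. A left-invariant vertical form $\eta$ has length proportional to $e^{-2r}$, and $f(r)\eta$ is harmonic if and only if $f''+(Q-4)f'-8(m-1)f=0$. So the third scalar is $8$, which is less than $Q-1$.

The characteristic exponents are $-Q/2\pm\sqrt{Q^2/4-\kappa-z}$, and the limiting system is diagonalizable. Since $G_z$ is square integrable at infinity, only the lower signs occur. The perturbation is integrable, so the bound follows from Levinson's theorem.
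\end{proof}

Let $\omega$ be a $1$-form on $X$ with $\Box\omega=z\omega$, $z\leq0$. Apply $G_z(\Box-z)$ to a cutoff of $\omega$. Lemma~\ref{green} and interior elliptic estimates give
\begin{equation}\label{mean}
|\omega(x)|\leq Ce^{(1-Q)r}\int_{r\leq d(x,y)\leq r+3}|\omega(y)|\,dy\qquad(r\geq1).
\end{equation}

\subsection{The setting}\label{sec:set}

Until Section~\ref{sec:end}, we allow $\Lambda$ to be the product of a cocompact lattice in $G'$ and a finite group acting trivially on $X'$. Let $\cN=L\Lambda$, with canonical unitaries $\lambda_h$, trace $\tau$ and Fourier coefficients $\hat x(h)$.

Fix a nonzero projection $p\in\cN$ and a homomorphism $u$ from $\Gamma$ to the unitary group of $p\cN p$. Let $R_\gamma$ be right multiplication by $u_\gamma^*$ on $\ell^2\Lambda=L^2\cN$. Then $R$ and $\lambda$ define a unitary representation of $\Gamma\times\Lambda$ on $\cH=(L^2\cN)p$. We assume:
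\begin{enumerate}
\item[(a)] $\cH$ has no nonzero finite-dimensional $\Gamma$-invariant subspace;
\item[(b)] $u(\Gamma)'\cap p\cN p=\mathbb Cp$.
\end{enumerate}
By (a), each function $\gamma\mapsto|\hat u_\gamma(h)|^2$ has mean zero, and $u_\gamma\to0$ weakly along a sequence. By (a) and property (T), $u\otimes\bar u$ has no almost invariant vectors.

Let $P_j$ be the projection of $\ell^2\Lambda$ onto the shell $\{j\leq|h|<j+1\}$.

\begin{lemma}\label{short}
We have
$$\sum_{\gamma\in\Gamma_r}\sum_h|\hat u_\gamma(h)|^2e^{-2|h|}\leq Ce^{(Q-2)r},\qquad
\Big\|\sum_{\gamma\in\Gamma_r}R_\gamma P_jR_\gamma^*\Big\|\leq Ce^{Qr+2(j-r)}.$$
\end{lemma}

\begin{proof}
The Fourier multiplier $\varphi'$ is completely positive on $\cN$. Hence the nonnegative function $\psi(\gamma)=\sum_h|\hat u_\gamma(h)|^2\varphi'(h)$ is positive definite on $\Gamma$. It has mean zero, so its cyclic representation has no invariant vectors. Lemma~\ref{avg} gives the first bound, and also
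$$\sum_{\gamma,\gamma'\in\Gamma_r}\psi(\gamma^{-1}\gamma')\leq Ce^{(2Q-4)r}.$$

If $x$ is supported on one shell, right multiplication by $x$, compressed by $P_j$, has norm at most $C\|x\|_2$. This is the Haagerup inequality of \cite{Jol90}. Indeed, sorting the matrix entries $(h,h')$ by the midpoint of $[ho',h'o']$ splits the operator into boundedly overlapping blocks of Hilbert--Schmidt norm at most $C\|x\|_2$. Only shells of radius at most $2j+2$ contribute. Therefore
$$\|P_jR_\gamma P_j\|\leq C\sum_{l\leq2j+2}\|P_lu_\gamma\|_2\leq Ce^{2j}\psi(\gamma)^{1/2}.$$
The second norm in the lemma equals that of the operator matrix $(P_jR_{\gamma^{-1}\gamma'}P_j)_{\gamma,\gamma'\in\Gamma_r}$. It is at most the $\ell^2$-norm of the norms of the entries.
\end{proof}

\section{Uniformly bounded representations}\label{sec:ub}

Bounded representations of $G'$ approaching the trivial one were constructed by Cowling and Dooley \cite{Cow83,Doo04}, and their limit was studied by Nishikawa \cite{Nis20}. We need some additional properties, so we give a direct construction in the spirit of \cite{PS86}. Only $G'$ occurs in this section, and we drop the primes.

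\begin{proposition}\label{ub}
For $0\leq t\leq\frac12$ there are representations $\pi_t$ of $G$, unitary on $K$, on Hilbert spaces $H_t$ of distributions on $S$, with the following properties.
\begin{enumerate}
\item $\sup_{t,g}\|\pi_t(g)\|<\infty$.
\item For $t>0$ the coefficients of $\pi_t$ vanish at infinity. There are unit vectors $\zeta_t\in H_t$ with $\|\pi_t(g)\zeta_t-\zeta_t\|\to0$ as $t\to0$, for every $g$.
\item On dense subspaces of $H_0$ and its dual, the coefficients of $\pi_0$ are $O(e^{-|g|})$.
\item Let $t_i\to0$, where $t_i=0$ is allowed. The limit of distributions is a bounded intertwiner $\prod_\cU H_{t_i}\to H_0$, and $G$ acts unitarily on its kernel.
\end{enumerate}
\end{proposition}

\subsection{The norm}

Let $g_s\in A$ be the translation by $s$ along the geodesic from $\xi_-$ to $\xi_+$. Let $W$ be the Sobolev space $W^{2Q,2}(S)$ with a $K$-invariant norm. It embeds compactly into $C^Q(S)$. The group acts on $W$ by
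$$(g\cdot f)(\xi)=e^{-t\beta_\xi(go)}f(g^{-1}\xi),$$
and $\pi_t$ is the contragredient action on $W^*$. For $x=go$ put $\|f\|_x=\|g^{-1}\cdot f\|_W$, and use the same symbol for the dual norm.

Fix a smooth $M$-invariant function $\chi$ on $S$, equal to $0$ near $\xi_-$ and to $1$ near $\xi_+$. For $x\neq y$ put $\chi_{y,x}=\chi\circ g^{-1}$, where $go=x$ and the ray from $x$ through $y$ ends at $g\xi_-$. Let $H_t$ consist of the $\phi\in W^*$ for which
\begin{equation}\label{norm}
\|\phi\|^2=t^{-1}|\phi(1)|^2+\|\phi\|_o^2+\int_X\|\chi_{o,x}\phi\|_x^2\,dx
\end{equation}
is finite. For $t=0$ we require $\phi(1)=0$ and omit the first term. The $K$-finite vectors are dense, and they are smooth.

Fix a large compact set $D\subset S\setminus\{\xi_-\}$, then a large radius $r_0$, and put
$$n_x(\phi)^2=\int_{B(x,r_0)}\|\chi_{o,y}\phi\|_y^2\,dy+1_{\{d(o,x)\leq r_0\}}\|\phi\|_o^2.$$
Both the integral of $n_x(\phi)^2$ and its sum over any $1$-separated set are at most $C\|\phi\|^2$. If $g=kg_s$ with $k\in K$, $s\geq0$, and $f$ is supported in $gD$, then
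\begin{equation}\label{atom}
|\phi(f)|\leq Cn_{go}(\phi)\|f\|_{go}.
\end{equation}
For bounded $s$ this is clear. For large $s$ we have $\chi_{o,y}=1$ on $gD$ for all $y$ in a ball of fixed radius about $kg_{s-s_0}o$, where $s_0$ depends only on $D$.

\subsection{Decomposition along a geodesic}

In exponential coordinates on $S\setminus\{\xi_+\}$ centred at $\xi_-$, the map $g_s^{-1}$ is linear, with eigenvalues $e^{-s},e^{-2s}$ and determinant $e^{-Qs}$. So on compact sets, for $s\geq0$ and $i\leq2Q$,
\begin{equation}\label{scale}
\|\partial^i(f\circ g_s^{-1})\|_{L^2}\leq Ce^{-is}\min\big(\|f\|_{C^i},e^{Qs/2}\|f\|_W\big).
\end{equation}
There the multiplier in $g_s\cdot f$ is bounded with all its derivatives. If $f(\xi_-)=0$, it follows that $g_s\cdot f$ has Sobolev norm $O(e^{-s}\|f\|_W)$ on compact subsets of $S\setminus\{\xi_+\}$.

Let $l\in\mathbb N$ and $\psi_j=(1-\chi)\circ g_j^{-1}$. Decompose $g_l\cdot f$ by means of
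$$1=\psi_0+\sum_{j=1}^l(\psi_j-\psi_{j-1})+(1-\psi_l).$$
With $x_j=kg_jo$ and $n_j=n_{x_j}(\phi)$, the estimate \eqref{atom} yields
\begin{equation}\label{dec1}
|\phi(kg_l\cdot f)|\leq C\|f\|_W\sum_{j=0}^le^{j-l}n_j\qquad(f(\xi_-)=0).
\end{equation}
Moreover $g_1\cdot1=e^{-t}+f_t$, where $f_t(\xi_-)=0$ and $\|f_t\|_W=O(t)$. Iterating this identity and using \eqref{dec1}, we get
\begin{equation}\label{dec2}
|\phi(kg_l\cdot1)|\leq e^{-tl}|\phi(1)|+Ct\sum_{j=0}^le^{t(j-l)}n_j.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{ub}]
(1) Since $g_s\in Kg_1Kg_1K$ for $0\leq s\leq1$, we may take $g=kg_l$. The norm of $\pi_t(g)^{-1}\phi$ is obtained from \eqref{norm} by replacing $1$ with $g\cdot1$ and $o$ with $go$.

The first term is at most $C\|\phi\|^2$ by \eqref{dec2} and Cauchy--Schwarz. Outside a fixed neighbourhood of $[o,go]$, the points $o$ and $go$ subtend a small angle at $x$. There $\|\chi_{go,x}\phi\|_x\leq Cn_x(\phi)$ by \eqref{atom}. What remains is at most $C\sum_{i\leq l}\|\phi\|_{x_i}^2$. By \eqref{dec1} and \eqref{dec2},
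$$\|\phi\|_{x_i}\leq Ce^{-ti}|\phi(1)|+C\sum_{j\leq i}\big(e^{j-i}+te^{t(j-i)}\big)n_j.$$
The convolution kernel is bounded in $\ell^1$ uniformly in $t$, which proves (1).

(2), (3) For smooth $\phi$ we have $n_x(\phi)\leq C\|\phi\|_\infty e^{-(Q-t)d(o,x)}$. So \eqref{dec1} and \eqref{dec2} give the statements about coefficients. For fixed $g$, the distribution $\pi_t(g)\nu-\nu$ has bounded density and total mass $O(t)$. Its norm therefore stays bounded as $t\to0$, while $\|\nu\|\geq t^{-1/2}$. Take $\zeta_t=\nu/\|\nu\|$.

(4) Fatou's lemma shows that the limit maps boundedly into $H_0$, and it clearly intertwines. Split $f\in W$ by a smooth partition of unity subordinate to $O(e^{Qj})$ shadows of points at distance $j$ from $o$. Then \eqref{atom} and \eqref{scale} give
$$|\phi(f)|\leq C\|\phi\|\big(e^{Qj/2}\|f\|_{C^Q}+e^{-j}\|f\|_W\big).$$
Hence the union of the unit balls of the $H_t$ is precompact in $W^*$. An element $(\phi_i)$ of the kernel thus satisfies $\|\phi_i\|_o\to0$ along $\cU$.

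Fix $g$ and compare the norms based at $o$ and at $go$. The difference of the first terms tends to zero, because $\|g\cdot1-1\|_W=O(t)$. The second terms and the integrals over bounded sets tend to zero. Finally, the angle subtended by $o$ and $go$ tends to zero as $x\to\infty$. So \eqref{atom} gives $\|(\chi_{go,x}-\chi_{o,x})\phi\|_x=o(1)\,n_x(\phi)$. The two norms have the same limit.
\end{proof}

\section{Preservation of lengths}\label{sec:len}

\subsection{Bimodules and their ultraproducts}

Let $\pi$ be a bounded representation of $G'$ on $H$, unitary on $K'$. Define an invertible operator $U$ on $H\otimes\ell^2\Lambda$ by $U(\phi\otimes\delta_h)=\pi(h)\phi\otimes\delta_h$. Then
$$L(x)=U(1\otimes x)U^{-1}$$
is a normal homomorphism $\cN\to B(H)\bar\otimes\cN$ with $L(\lambda_h)=\pi(h)\otimes\lambda_h$. It commutes with right multiplication by $\cN$. The operators $\sigma(\gamma)=L(u_\gamma)(1\otimes R_\gamma)$ form a bounded representation of $\Gamma$ on the range of the idempotent $\sigma(1)$. Statements about $\sigma$ always refer to this range. We have
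\begin{equation}\label{coef}
\langle\sigma(\gamma)(\phi\otimes\delta_k),\phi'\otimes\delta_l\rangle
=\sum_h\hat u_\gamma(h)\overline{\hat u_\gamma(l^{-1}hk)}\,\langle\pi(h)\phi,\phi'\rangle.
\end{equation}

Now let $(\pi_i,H_i)$ be a sequence of such representations with a common bound. Put
$$\cK=\prod\nolimits_\cU(H_i\otimes\ell^2\Lambda),\qquad
\cK_{\rm fin}=\Big(\prod\nolimits_\cU H_i\Big)\otimes\ell^2\Lambda\subset\cK.$$
On $\cK$ the right action is a $*$-representation, and the left action is similar to one. Each splits into a normal and a singular part. The two idempotents onto the normal parts and the orthogonal projection onto $\cK_{\rm fin}$ commute with each other and with both actions. Hence
$$\cK=\cK_{\rm r}\oplus\cK_{\rm l}\oplus\cK_\infty\oplus\cK_{\rm fin}$$
as bimodules. Here the right action is singular on $\cK_{\rm r}$, and the left action is singular on $\cK_{\rm l}$. Both actions are normal on $\cK_\infty$, which is orthogonal to $\cK_{\rm fin}$.

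\begin{lemma}\label{parts}\leavevmode
\begin{enumerate}
\item $\sigma$ is unitarizable on $\cK_\infty$.
\item Every $\Gamma$-invariant vector lies in $\cK_{\rm fin}$.
\item Let $v\in\cK_{\rm r}\oplus\cK_{\rm l}$ and $w\in\cK$. Then $e^{(1-Q)r}\sum_{\gamma\in\Gamma_r}|\langle\sigma(\gamma)v,w\rangle|$ is at most $C\|v\|\|w\|$ and tends to zero as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give $H_i$ the norm $\|\pi_i(g)^{-1}\phi\|$ over the point $go'\in X'$. The group $\Lambda$ acts unitarily on the resulting space $L^2(X';H_i)$, by a subrepresentation of a multiple of $\ell^2\Lambda$. So $L^2(X';H_i)\otimes\ell^2\Lambda$ is contained in a multiple of the coarse bimodule $\ell^2\Lambda\otimes\ell^2\Lambda$.

Let $Z_h$ be the $1$-neighbourhood of $[o',ho']$. The maps
$$\phi\otimes\delta_h\longmapsto\operatorname{vol}(Z_h)^{-1/2}1_{Z_h}\phi\otimes\delta_h$$
are uniformly bounded above and below. For fixed $k,l$, the symmetric difference of $kZ_h$ and $Z_{khl}$ has volume $o(|h|)$. So these maps embed $\cK_{\rm fin}^\perp$ equivariantly for $\Lambda\times\Lambda$ into an ultraproduct of coarse bimodules.

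Use the pulled back inner product on $\cK_\infty$. Both actions are then $*$-preserving on $\mathbb C\Lambda$, and by normality on $\cN$. This proves (1).

(2) The action of $\mathbb C\Lambda\otimes\mathbb C\Lambda^{\rm op}$ on $\cK_\infty$ is bounded for the minimal tensor norm. By \cite{CH89}, the identity of $\cN$ is a pointwise weak$^*$ limit of finitely supported multipliers with bounded cb-norms. By normality, the action of $\cN\otimes\cN^{\rm op}$ is bounded for the minimal norm as well (compare \cite{Oza04}). An invariant vector in $\cK_\infty$ would give almost invariant vectors for $u\otimes\bar u$, so there is none.

The map $\phi\otimes\delta_h\mapsto\pi_i(h)^{-1}\phi\otimes\delta_{h^{-1}}$ exchanges the two actions and replaces $u$ by $\bar u$. For the rest of the proof it therefore suffices to treat $\cK_{\rm r}$.

Let $v=(v_i)\in\cK_{\rm r}$. View $v_i$ as a column with entries in $L^2\cN$, so that $|v_i|\in L^2(p\cN p)$ and $|v_i^*|\in L^2(B(H_i)\bar\otimes\cN)$. By singularity, $v=vq$ for projections $q$ of arbitrarily small trace. Hence, along $\cU$,
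\begin{equation}\label{thin}
\Tr|v_i^*|=\tau(|v_i|)\longrightarrow0.
\end{equation}
Write $v_i=|v_i^*|^{1/2}s_i|v_i|^{1/2}$ with a partial isometry $s_i$, and do the same for $w=(w_i)$. Cauchy--Schwarz gives $|\langle\sigma(\gamma)v,w\rangle|^2\leq I(\gamma)J(\gamma)$, where
\begin{align*}
I(\gamma)&=\lim_\cU\tau\big(u_\gamma|v_i|u_\gamma^*|w_i|\big)\geq0,\\
J(\gamma)&=\lim_\cU\Tr\big(L(u_\gamma)|v_i^*|L(u_\gamma)^*|w_i^*|\big)\geq0.
\end{align*}
Clearly $J\leq C\|v\|\|w\|$. Apply Lemma~\ref{avg} to $\Ad u$ on $L^2(p\cN p)\ominus\mathbb Cp$. In view of (b) and \eqref{thin}, we obtain
$$\sum_{\gamma\in\Gamma_r}I(\gamma)\leq Ce^{(Q-2)r}\|v\|\|w\|.$$
This proves the bound in (3), and with it (2).

(3) It remains to show that $\sum_{\Gamma_r}J=o(e^{Qr})$. Consider the action $T\mapsto L(u_\gamma)TL(u_\gamma)^*$ on $L^2(B(H_i)\bar\otimes\cN)$. The map $T\otimes\lambda_h\mapsto T\pi_i(h)^*\otimes\delta_h$ identifies it with the representation $\sigma$ attached to $\pi_i\otimes\bar\pi_i$. Apply (2) to this sequence. It shows that every invariant vector in the ultraproduct lies in the closed span of the vectors $(T_i\otimes\lambda_h)$, with $(T_i)$ bounded in Hilbert--Schmidt norm.

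These vectors are bounded in operator norm. By \eqref{thin}, they are orthogonal to the orbit of $(|v_i^*|)$. So the closed span of this orbit has no invariant vectors, and Lemma~\ref{avg} applies.
\end{proof}

\subsection{Harmonic forms}

Let $\sigma_t$ be the representation of $\Gamma$ attached to $\pi_t$.

\begin{lemma}\label{cpt}
Let $z\leq0$ and $t_i\to0$, where $t_i=0$ is allowed. Let $\omega_i\in\cE^1(\sigma_{t_i})$ be unit vectors with $\|(\Box-z)\omega_i\|\to0$. Then their limit as distributions is a nonzero solution of $\Box\omega=z\omega$ in $\cE^1(\sigma_0)$.
\end{lemma}

\begin{proof}
Replacing $\omega_i$ by $e^{z-\Box}\omega_i$ changes it by $o(1)$ and bounds all its derivatives. Since $\Gamma$ is cocompact, $x\mapsto(\omega_i(x))$ is a nonzero equivariant eigenform with values in $\cK$.

Its component in $\cK_{\rm r}\oplus\cK_{\rm l}$ vanishes. To see this, pair it with a vector $w$, apply \eqref{mean}, and unfold the integral over a compact fundamental domain. By Lemma~\ref{parts}(3) and dominated convergence, the right side tends to zero.

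An equivariant eigenform with $z\leq0$ and values in a unitarizable representation also vanishes. Indeed, integration by parts shows that it is closed and coclosed, and by property (T) it is exact. Hence our form takes values in $\cK_{\rm fin}$. By Proposition~\ref{ub}(4), the same argument shows that its image in $H_0\otimes\ell^2\Lambda$ is nonzero.
\end{proof}

\begin{lemma}\label{harm}
The kernel of $\Box$ on $\cE^1(\sigma_0)$ is nonzero.
\end{lemma}

\begin{proof}
Let $T_s=e^{s\Delta}$ be the heat semigroup on functions. For a smooth equivariant map $\Psi$,
$$T_s\|\Psi\|^2-\|T_s\Psi\|^2=2\int_0^sT_{s-r}\|dT_r\Psi\|^2\,dr$$
pointwise on $X$. Compare the Hilbert norm with an equivalent invariant norm and integrate against $\vartheta$. This gives $\int_0^\infty\|dT_r\Psi\|^2dr\leq C\|\Psi\|^2$, where $C$ depends only on the bound of the representation. Applied to the contragredient representation, this yields by duality the Markov type inequality (compare \cite{NPSS06})
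\begin{equation}\label{markov}
\|T_s\Psi-\Psi\|\leq C\sqrt s\,\|d\Psi\|.
\end{equation}

Suppose that $\|d\Phi\|\leq C_0\|\Delta\Phi\|$ for all smooth $\Phi\in\cE^0(\sigma_t)$ and all small $t>0$. Put $Y=s^{-1}\int_0^sT_r\,dr$, so that $\Delta Y=(T_s-1)/s$. By \eqref{markov}, for a large $s$ independent of $t$,
$$\|dY\Psi\|\leq\tfrac12\|d\Psi\|,\qquad\|Y\Psi-\Psi\|\leq C\|d\Psi\|.$$
So $Y^k\Psi$ converges to an invariant vector within distance $C\|d\Psi\|$ of $\Psi$.

For $t>0$, \eqref{coef} shows that $\sigma_t(\gamma)\to0$ weakly whenever $u_\gamma\to0$ weakly. Thus $\sigma_t$ has no invariant vectors, and $\|\Psi\|\leq C\|d\Psi\|$ uniformly in $t$. On the other hand, for $x\in\cN$,
$$\|L(x)(\zeta_t\otimes1)-\zeta_t\otimes x\|^2=\sum_h|\hat x(h)|^2\|\pi_t(h)\zeta_t-\zeta_t\|^2\longrightarrow0.$$
So the vectors $v_t=\sigma_t(1)(\zeta_t\otimes1)$ are almost invariant, with norms tending to $\|p\|_2$. The maps $\Psi_{v_t}$ give a contradiction.

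Hence there are $t_i\to0$ and $\Phi_i$ with $\|d\Phi_i\|=1$ and $\|\Delta\Phi_i\|\to0$. The forms $\omega_i=dT_1\Phi_i$ satisfy $\|\omega_i\|\to1$ and $\|\Box\omega_i\|\to0$. Apply Lemma~\ref{cpt}.
\end{proof}

We can now show that a positive proportion of $u_\gamma$ has length $|\gamma|+O(1)$.

\begin{proposition}\label{overlap}
There are $l_0,c>0$ such that, for all small $\epsilon>0$,
$$\epsilon\sum_\gamma e^{-(Q+\epsilon)|\gamma|}\sum_{||h|-|\gamma||\leq l_0}|\hat u_\gamma(h)|^2\geq c.$$
\end{proposition}

\begin{proof}
Consider $\Box$ on $\cE^1(\sigma_0)$ and let $z\leq0$. By Lemma~\ref{cpt} with $t_i=0$, the operator $\Box-z$ has no weakly null sequence of approximate unit null vectors. So it has closed range and finite-dimensional kernel. For very negative $z$ it is inverted by the integrable kernel $G_z$. By the analytic Fredholm theorem, $(\Box-z)^{-1}$ is meromorphic near $(-\infty,0]$. By Lemma~\ref{harm} it has a pole at $0$.

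Consider the forms $\sum_\gamma\gamma_*\omega\otimes\sigma_0(\gamma)(\phi\otimes\delta_k)$, where $\omega$ is a smooth compactly supported $1$-form and $\phi$ is as in Proposition~\ref{ub}(3). They are total, and so are the analogous forms for the dual representation. Some coefficient $F(z)$ of the resolvent between two such forms therefore has a pole at $0$.

For very negative $z$, the function $F(z)$ is the sum over $\gamma$ of $\langle G_z\gamma_*\omega,\omega'\rangle$ times the coefficient \eqref{coef}. By Lemma~\ref{green}, this series is dominated by
$$C\sum_\gamma e^{-(Q+\epsilon(z))|\gamma|}\sum_h|\hat u_\gamma(h)|^2e^{|\gamma|-|h|}.$$
By Lemma~\ref{short} and Cauchy--Schwarz, it converges locally uniformly near $(-\infty,0)$, and hence represents $F$ there. Since $\epsilon(z)\asymp|z|$ as $z\uparrow0$, the displayed sum is at least $c/\epsilon(z)$.

The terms with $|h|>|\gamma|+l_0$ contribute at most $Ce^{-l_0}/\epsilon(z)$. By Lemma~\ref{short}, so do the terms with $|h|<|\gamma|-l_0$. Choose $l_0$ large.
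\end{proof}

\section{Spectral measures on the boundary}\label{sec:bd}

\subsection{Construction}

Let $\mathcal Y\simeq\overline{X'}\times\mathbb R$ be the union of $\cC'$ and the functions $d(q,\cdot)+s$, $q\in X'$. Its coordinates are the centre and the value at $o'$. For a bounded function $f$ on $\mathcal Y$, let $f_s$ be multiplication by $h\mapsto f(d(ho',\cdot)-s)$ on $\ell^2\Lambda$. Let $x_\xi(s)$ be the unit speed ray from $o$ to $\xi$, and define operators on $\cH$ by
$$F_{\xi,s}(f)=\sum_\gamma\vartheta(\gamma^{-1}x_\xi(s))\,R_\gamma f_sR_\gamma^*.$$

Take the weak$^*$ limit in $L^\infty(S;B(\cH))$ of $\epsilon\int_0^\infty e^{-\epsilon s}F_{\xi,s}(f)\,ds$, as $\epsilon=1/i\to0$ along $\cU$. For $f\in C_0(\mathcal Y)$ this defines positive operator-valued measures $D_{\beta_\xi}$ of total mass at most $1$. For $f\in C(\overline{X'})$ it defines such measures $E_\xi$ of total mass $1$. Put $D_{\alpha+s}(A+s)=D_\alpha(A)$. Rays with the same endpoint converge to each other after a shift of time. Therefore
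\begin{equation}\label{cov}
\lambda_hD_\alpha(A)\lambda_h^*=D_\alpha(hA),\qquad R_\gamma D_\alpha(A)R_\gamma^*=D_{\gamma\alpha}(A),
\end{equation}
and likewise for $E_\xi$.

We have $\int_S\vartheta(\gamma^{-1}x_\xi(s))\,d\nu\leq Ce^{-Qs}$. So Lemma~\ref{short} shows that $E_\xi$ is carried by $S'$, that $D_\alpha$ is carried by $\cC'$, and that
\begin{equation}\label{mom}
\int_S\int_{\cC'}e^{-a(o')}\,dD_{\beta_\xi}(a)\,d\nu(\xi)\leq C
\end{equation}
as an operator inequality. By Proposition~\ref{overlap}, $D\neq0$.

A bounded $\Gamma$-equivariant field on $S$ of operators commuting with $\Lambda$ is an equivariant map into $L^2(p\cN p)$. It is constant, and by (b) it is a scalar. In particular, $D_\alpha(\cC')$ is a positive scalar.

\begin{lemma}\label{sharp}
Each $E_\xi$ is projection-valued, and $D_{\beta_\xi}(fg)=D_{\beta_\xi}(f)E_\xi(g)$ for $f\in C_0(\cC')$ and $g\in C(S')$.
\end{lemma}

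\begin{proof}
Let $f\in C_c(\mathcal Y)$ and $g\in C(\overline{X'})$ take values in $[0,1]$. Assume that the centres of $\operatorname{supp}f$ lie outside $\operatorname{supp}g$. If $f_s(h)g(hq)\neq0$, then $h^{-1}o'$ is within bounded distance of the point at time $s$ on $[o',q]$. So $\sum_hf_s(h)g(hq)\leq C$, uniformly in $q$ and $s$.

Integrate over $q$ against the measure $\langle E_\eta(\cdot)p,p\rangle$. By covariance, this gives $\Tr(f_sE_\eta(g))\leq C$. Lower semicontinuity of the trace then gives
\begin{equation}\label{hs}
\Tr\big(D_{\beta_\xi}(f)E_\eta(g)\big)\leq C.
\end{equation}

Now let $v=\lambda_kp$. In the term of $F_{\xi,s}$ indexed by $\gamma$, substitute $\eta=\gamma^{-1}\xi$. The Jacobian is $O(e^{-Qs})$, so
$$\int_S\|F_{\xi,s}(f)E_\xi(g)v\|^2d\nu(\xi)\leq Ce^{-Qs}\int_S\sum_{|\gamma|=s+O(1)}\|f_s^{1/2}E_\eta(g)R_\gamma^*v\|^2d\nu(\eta).$$
The operators $f_s^{1/2}E_\eta(g)$ have bounded Hilbert--Schmidt norm. By Lemma~\ref{short} with $j$ fixed, the right side is $O(e^{-2s})$. Thus $D_{\beta_\xi}(f)E_\xi(g)=0$.

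By regularity, $D_{\beta_\xi}(A)E_\xi(B)=0$ for all Borel sets such that the centres of $A$ lie outside $B$. This implies the product formula. Since $D_{\beta_\xi}(\cC')$ is a positive scalar, $E_\xi$ is multiplicative.
\end{proof}

The form $\int e^{-a(o')}dD_\alpha(a)$ is closed and has trivial kernel. It is densely defined by \eqref{mom}. So it equals $e^{-\mathsf A_\alpha}$ for a self-adjoint operator $\mathsf A_\alpha$, which commutes with $E_\xi$ for the centre $\xi$ of $\alpha$. Let $E_\alpha$ be the joint spectral measure of $E_\xi$ and $\mathsf A_\alpha$ on $\cC'=S'\times\mathbb R$. By Lemma~\ref{sharp}, it again satisfies \eqref{cov}, \eqref{mom} and $E_{\alpha+s}(A+s)=E_\alpha(A)$.

The operator $e^{-is\mathsf A_\alpha}\int e^{isa(o')}dD_\alpha(a)$ depends only on $\xi$. It commutes with $\Lambda$ and is $\Gamma$-equivariant, so it is a scalar. This scalar is a continuous positive definite function of $s$. Hence $D_\alpha$ is the convolution of $E_\alpha$, in the real variable, with a fixed nonzero positive measure. By \eqref{hs},
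\begin{equation}\label{hs2}
\|E_{\beta_\xi}(A)E_\eta(B)\|_{\rm HS}\leq C_{A,B}
\end{equation}
for compact $A\subset\cC'$ and $B\subset S'$ such that the centres of $A$ lie outside $B$.

\subsection{Distances between horospheres}

\begin{proposition}\label{two}
After adding a constant to all $\mathsf A_\alpha$, the following holds for almost all $\alpha,\beta\in\cC$. If $A,B\subset\cC'$ are compact and $[a,b]\neq[\alpha,\beta]$ on $A\times B$, then $E_\alpha(A)E_\beta(B)=0$.
\end{proposition}

\begin{proof}
Let $P_{\xi,\eta}$ be the operator-valued distribution on $\cC'\times\cC'$ given by $P_{\xi,\eta}(f\otimes g)=E_{\beta_\xi}(f)E_{\beta_\eta}(g)$. We locate its support by applying it to the kernel $e^{-t[a,b]}$ with $t=\frac14$.

\emph{Step 1: an estimate near the diagonal.}
For $F\in L^2(S;\cH)$ and $l\in\mathbb Z$ put $F_l(\xi)=E_{\beta_\xi}(\{l\leq a(o')<l+1\})F(\xi)$. For $j\geq0$, let $U$ run through a cover of $S'$ by visual balls of radius $Ce^{-j}$ with bounded overlap. Since $\Lambda$ is cocompact, for each $U$ there is $h\in\Lambda$ with $a(ho')=a(o')-j+O(1)$ for all $a$ centred in $U$. By \eqref{cov} and \eqref{mom},
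$$\Big\|\int_SE_{\beta_\xi}\big(U\times[l,l+1)\big)\,d\nu\Big\|\leq C\min(1,e^{l-j}).$$
Any field of projections satisfies $\|\int\Pi_\xi F(\xi)\|^2\leq\|\int\Pi_\xi\|\int\|\Pi_\xi F(\xi)\|^2$. So for functions $|f_U|\leq1_U$,
\begin{equation}\label{sq}
\sum_U\Big\|\int_SE_\xi(f_U)F_l(\xi)\,d\nu\Big\|^2\leq C\min(1,e^{l-j})\|F_l\|^2.
\end{equation}

\emph{Step 2: a bounded invariant form.}
For a smooth kernel $k$ on $\cC'\times\cC'$, and for $F,F'$ with finitely many nonzero components, put
$$q[k](F,F')=\iint\langle P_{\xi,\eta}(k)F(\eta),F'(\xi)\rangle\,d\nu(\xi)\,d\nu(\eta).$$

Call a sequence of kernels $k_j$ on $S'\times S'$ \emph{admissible} if it has two properties. First, $k_j$ is supported in $\{\varrho'\leq Ce^{-j}\}$. Second, $k_j$ is bounded in $C^\infty$ after any ball of radius $Ce^{-j}$ is dilated to unit size by an element of $G'$. Fourier series in the dilated charts then give
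$$k_j=\sum_ic_i\sum_Uf_{i,U}\otimes g_{i,U},\qquad|f_{i,U}|,|g_{i,U}|\leq1_U,\quad\sum_i|c_i|\leq C.$$
Hence \eqref{sq} implies
$$\big|q[e^{t(2j-a(o')-b(o'))}k_j](F,F')\big|\leq Cw_j(F)w_j(F'),\qquad w_j(F)=\sum_le^{-|j-l|/4}\|F_l\|.$$
Note that $\sum_jw_j(F)^2\leq C\|F\|^2$.

Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ on $[0,1]$, and put $\chi_j=\chi(e^j\varrho')$. The kernels $(e^j\varrho')^{-2t}(\chi_j-\chi_{j+1})$ are admissible. So the forms $q[(1-\chi_j)e^{-t[a,b]}]$ converge to the form of a bounded operator $\mathsf Q$ on $L^2(S;\cH)$.

For $h\in\Lambda$, the kernels $(e^j\varrho')^{-2t}(\chi_j-\chi_j\circ h)$ are admissible too, so $\mathsf Q$ commutes with $\Lambda$. By \eqref{cov}, the form of $\mathsf Q$ is invariant under
$$(\gamma F)(\xi)=e^{-(Q-t)\beta_\xi(\gamma o)}R_\gamma F(\gamma^{-1}\xi).$$

\emph{Step 3: identification of $\mathsf Q$.}
For $x\in X$ put $e_x(\eta)=e^{-(Q-t)\beta_\eta(x)}$ and
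$$\Psi(x,\xi)=e^{t\beta_\xi(x)}\,\mathsf Q(e_x\otimes p)(\xi)\in L^2(p\cN p).$$
By Step 2, $\Psi(\gamma x,\gamma\xi)=u_\gamma\Psi(x,\xi)u_\gamma^*$. As $X\times S=G/M$, this makes $\Psi$ a vector in the unitary representation $\Ind_\Gamma^G\Ad u$.

As functions of $x$, both $e_x$ and $e^{-t\beta_\xi(x)}$ are eigenfunctions of $\Delta$ with the same eigenvalue. Choose a positive radial bump function which reproduces these eigenfunctions under convolution. The resulting identity says that $\Psi$ is fixed by a probability measure on $AN$ whose support is a neighbourhood of the identity. By strict convexity $\Psi$ is $AN$-invariant, hence $G$-invariant. By (b) it is a constant multiple of $p$.

The scalar Knapp--Stein operator $\mathsf Q_0$, with kernel $\varrho^{-2t}$, maps $e_x$ to a fixed positive multiple of $\xi\mapsto e^{-t\beta_\xi(x)}$. The $e_x$ are total in $L^2(S)$, since the Poisson transform with exponent $Q-t>Q/2$ is injective. So $\mathsf Q=c_0\,\mathsf Q_0\otimes1$ for some $c_0\in\mathbb C$.

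\emph{Step 4: localization.}
Multiply this identity on the left by $E_{\beta_\xi}(f)$ and on the right by $E_{\beta_\eta}(g)$, where $f,g\in C_c^\infty(\cC')$ have disjoint sets of centres. Both sides become integral operators on $S$, so their kernels agree. Thus, off the set of pairs with equal centres,
$$\big(e^{-t[a,b]}-c_0e^{-t[\beta_\xi,\beta_\eta]}\big)P_{\xi,\eta}=0.$$

The first factor tends to infinity as the centres approach each other. So for arbitrary $f,g\in C_c^\infty(\cC')$, the operator $P_{\xi,\eta}(\chi_j\cdot f\otimes g)$ is independent of $j$ for large $j$, locally uniformly in $\xi\neq\eta$. By \eqref{sq} we have $q[\chi_j](F,F')\to0$, so this operator vanishes.

Hence $P_{\xi,\eta}$ is supported on the zero set of the first factor. Since $P_{\xi,\eta}\neq0$, we get $c_0>0$. A shift of $\mathsf A$ makes $c_0=1$.
\end{proof}

\section{Commutativity and the main theorems}\label{sec:com}

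\subsection{The spectral measures commute}

\begin{proposition}\label{comm}
For almost all $\xi,\eta\in S$, the measures $E_\xi$ and $E_\eta$ commute.
\end{proposition}

\begin{proof}
\emph{Step 1: induction.}
Let $\cM$ be the von Neumann algebra of bounded measurable maps $G\times G'\to B(\cH)$ which are equivariant for $\Gamma\times\Lambda$. Integrating $\Tr$ over the compact quotient gives a semifinite trace. It is invariant under right translation by $G\times G'$. For \emph{every} $\alpha\in\cC$ define a spectral measure in $\cM$ by
$$\bE_\alpha(A)(g,g')=E_{g\alpha}(g'A),$$
and define $\bE_\xi$ in the same way.

These measures are covariant under $G\times G'$. In particular, $\bE_\alpha(f)$ and $\bE_\xi(f)$ depend strongly continuously on $\alpha$ and $\xi$. As $G$ is transitive on pairs of distinct points of $S$, Proposition~\ref{two} holds for $\bE_\alpha,\bE_\beta$ whenever $\alpha$ and $\beta$ have distinct centres. Together with \eqref{hs2}, it shows that $\bE_\alpha(A)\bE_\beta(B)\in L^2(\cM)$ for compact $A,B$.

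Let $\alpha$ be fixed by $MN$, with centre $\xi$. Let $\beta(0)$ be centred at the opposite fixed point of $A$, with $[\alpha,\beta(0)]=0$. Put $\beta(s)=\exp(sY)\beta(0)$, where $Y\neq0$ is horizontal in the Lie algebra of $N$. Then $[\alpha,\beta(s)]=0$, and the centre $\eta_s$ of $\beta(s)$ tends to $\xi$ as $s\to\infty$.

Left multiplication by $\bE_\alpha$ commutes with right multiplication by $\bE_{\beta(s)}$ on $L^2(\cM)$. So $A\times B\mapsto\|\bE_\alpha(A)\bE_{\beta(s)}(B)\|_2^2$ defines a Radon measure. It is $G'$-invariant, independent of $s$, and carried by
$$\mathcal V=\{(a,b):[a,b]=0\}\simeq G'/M'.$$
We obtain $G'$-equivariant isometries
$$J_s:L^2(\mathcal V)\to L^2(\cM),\qquad J_s(f\otimes g)=\bE_\alpha(f)\bE_{\beta(s)}(g).$$
They depend weakly continuously on $s$, and $J_{s'}^*J_s=J_0^*J_{s-s'}$.

\emph{Step 2: smoothness in $s$.}
The operator $J_0^*J_s$ commutes with $G'$ and with multiplication by functions of $a\in G'/M'N'$. By the imprimitivity theorem, it acts on the fibres $N'$ by right convolution with an $M'$-invariant distribution $\kappa_s$.

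Apply Proposition~\ref{two} to $\beta(0)$ and $\beta(1)$. It shows that $\kappa_1$ is supported on the set of $n$ with $[b_0,nb_0]=[\beta(0),\beta(1)]$, where $b_0$ is the base point of the fibre. This set is a Kor\'anyi sphere, hence compact.

Let $\delta_s(v,z)=(sv,s^2z)$ be the dilations of $N'$. Covariance under $A$ and the rule $\bE_{\alpha+r}(\,\cdot+r)=\bE_\alpha$ give $\kappa_s=(\delta_s)_*\kappa_1$ for $s>0$. Some element of $M$ maps $Y$ to $-Y$, and $\delta_{-1}$ is induced by an element of $M'$. So the formula holds for $s<0$ as well, and by continuity for $s=0$.

Trivialize $\mathcal V$ over a compact set $A\subset\cC'$ as $A\times N'$, using a bounded Borel section of $G'\to\cC'$. Let $A_1\subset A$ be Borel and $\phi\in C_c^\infty(N')$. Then $\langle J_s(1_{A_1}\otimes\phi),J_0(1_{A_1}\otimes\phi)\rangle$ is a constant multiple of
$$k_\phi(s)=\Big\langle\kappa_1,\ n\mapsto\int_{N'}\phi(n'\delta_sn)\overline{\phi(n')}\,dn'\Big\rangle.$$
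Since $\kappa_1$ has compact support, $k_\phi$ is smooth on $\mathbb R$. Hence the curve $s\mapsto J_s(1_{A_1}\otimes\phi)$ is smooth, and its $d$-th derivative has squared norm $C|k_\phi^{(2d)}(0)|$. Replacing $\phi$ by $\phi\circ\delta_{1/r}$ replaces $k_\phi(s)$ by $r^{Q'}k_\phi(s/r)$.

Let $\pi$ be a polynomial on $N'$, homogeneous of degree $d_0$. Let $\psi\in C_c^\infty(N')$ equal $1$ near the identity. We conclude that
\begin{equation}\label{poly}
\big\|\partial_s^dJ_s\big(1_{A_1}\otimes\pi\cdot(\psi\circ\delta_{1/r})\big)\big\|_2\leq Cr^{d_0+Q'/2-d}.
\end{equation}

\emph{Step 3: a Liouville argument.}
Let $A'\subset\cC'$ be compact, with centres disjoint from those of $A$. Consider the pairs $(a,b)\in\mathcal V$ with $a\in A$ and $[a',b]=0$ for some $a'\in A'$. They form a compact set, because the centre of $b$ cannot be close to the centres of both $a$ and $a'$.

By Proposition~\ref{two}, there is therefore a compact $Z\subset N'$, \emph{independent of $s$}, with the following property. For $F\in L^2(A\times N')$, the vector $J_s(F)\bE_\alpha(A')$ depends only on $F|_{A\times Z}$.

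Take $d>d_0+Q'/2$ and let $r\to\infty$ in \eqref{poly}. We find that $J_s(1_{A_1}\otimes\pi1_Z)\bE_\alpha(A')$ is a polynomial in $s$. It is bounded, hence constant. The functions $1_{A_1}\otimes\pi1_Z$ are total in $L^2(A\times Z)$. So for $f\in C(S')$ the operator
$$\bE_\alpha(A)\,\bE_{\eta_s}(f)\,\bE_\alpha(A')$$
is independent of $s$. As $s\to\infty$, it converges strongly to $\bE_\alpha(A)\bE_\xi(f)\bE_\alpha(A')=0$.

By regularity, $\bE_{\eta_0}(f)$ commutes with $\bE_\xi$. This is the claim.
\end{proof}

\begin{proposition}\label{atoms}
The space $\cH$ is an orthogonal sum of finite-dimensional subspaces which are permuted by $\Gamma\times\Lambda$. The group $\Lambda$ acts on them with finite stabilizers and finitely many orbits, and its finite direct factor preserves each of them.
\end{proposition}

\begin{proof}
The operators $\int_S\phi(\xi)E_\xi(f)\,d\nu$, with $\phi\in L^1(S)$ and $f\in C(S')$, generate an abelian von Neumann algebra $L^\infty(\Omega)$. It is normalized by $\Gamma\times\Lambda$ and commutes with the finite direct factor of $\Lambda$.

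The measure $\bar E=\int_SE_\xi\,d\nu$ is a $\Lambda$-equivariant family of probability measures on $S'$, indexed by $\Omega$. By \eqref{sq} and density, $\sum_U\|\bar E(U)v\|^2\to0$ as $j\to\infty$, for every $v\in\cH$. So almost all of these measures have no atoms. Their barycentres \cite{BCG95} define a $\Lambda$-equivariant map $\Omega\to X'$.

Choose a compact subset of $X'$ meeting every $\Lambda$-orbit, and let $q\in L^\infty(\Omega)$ be the indicator function of its preimage. Then $1\leq\sum_h\lambda_h^*q\lambda_h\leq C$, and therefore
$$\Tr q=\sum_h\langle q\lambda_hp,\lambda_hp\rangle\leq C.$$
So $q$ has finite rank. Hence $L^\infty(\Omega)$ is atomic, and the ranges of its minimal projections have the required properties.
\end{proof}

\subsection{Proofs of the theorems}\label{sec:end}

From now on $\Lambda$ is again a lattice in $G'$.

\begin{proof}[Proof of Theorem~\ref{A}]
The action of $\Gamma$ is given by a homomorphism $u$ into a corner of $M_k(\mathbb C)\otimes L\Lambda$. This algebra is a direct summand of $\cN=L(\Lambda\times F)$, where $F$ is a finite group with an irreducible representation $\mathbb C^k$. With $p=u_1$ we have $(L^2\cN)p=\mathbb C^k\otimes\cH$, and assumption (a) of Section~\ref{sec:set} holds.

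By Ozawa's theorem \cite{Oza04}, a diffuse subalgebra of a corner of $\cN$ has injective relative commutant. Suppose that $u(\Gamma)'\cap p\cN p$ had a diffuse summand. Then the corresponding part of $u$ would generate an injective finite algebra, and $u\otimes\bar u$ would have almost invariant vectors. This is impossible, so the relative commutant is atomic. After cutting by a minimal projection, (b) holds too.

The subspaces in Proposition~\ref{atoms} are $F$-invariant, so they come from subspaces of $\cH$. By (b) they form a single orbit. Hence $\cH=\Ind_\Sigma^{\Gamma\times\Lambda}V$ with $\dim V<\infty$. Here $\Sigma\cap\Lambda$ is finite, and the projection $\Gamma_\Sigma$ of $\Sigma$ to $\Gamma$ has finite index.

Intersect $\Sigma$ with a torsion-free finite index subgroup of $\Gamma\times\Lambda$. This gives the graph of a homomorphism $\delta:\Gamma_0\to\Lambda$, with $\Gamma_0$ of finite index. By (a) its image is infinite. By property (T) the image is not virtually cyclic, so it fixes no point of $S'$. By Corlette \cite{Cor88,Cor92}, there is a $\delta$-equivariant harmonic map $X\to X'$, and it is totally geodesic. This map is non-constant, hence an embedding. Thus $\delta$ is injective and the summand is standard.

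Its $L\Lambda$-dimension is
\begin{equation}\label{dim}
[\Gamma:\Gamma_\Sigma]\,\dim V\big/\#(\Sigma\cap\Lambda).
\end{equation}
The finite subgroups of $\Lambda$ have bounded order, so there are only finitely many summands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
An embedding of $L\Gamma$ gives a representation $\cH$ whose restriction to $\Gamma$ is contained in a multiple of $\ell^2\Gamma$. So Theorem~\ref{A} applies.

(1) Necessity follows at once. For sufficiency, induce the trivial representation from the graph of the embedding. If $m=n$, then $\delta(\Gamma_0)$ has cohomological dimension $4n$ and so has finite index in $\Lambda$. Then $\cH$ has finite $L\Gamma$-dimension, which means that the index is finite.

(2) If $\Lambda$ is torsion-free, then $\Sigma\cap\Lambda$ is trivial and \eqref{dim} is an integer. For $t=1$ there is a single summand, with $\Gamma_\Sigma=\Gamma$ and $\dim V=1$. So $\Sigma$ is the graph of a homomorphism $\delta:\Gamma\to\Lambda$. Its kernel is finite, hence trivial since $\Gamma$ is ICC.

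A unit vector $w\in V\subset\ell^2\Lambda$ has orthonormal $\Lambda$-translates, so it is a unitary in $L\Lambda$. The relation $\lambda_{\delta(\gamma)}w\,\theta(\lambda_\gamma)^*\in\mathbb Cw$ gives the stated formula.

(3) Apply (2) with $\Lambda=\Gamma$. The image of $\delta$ has finite index. Since the Euler characteristic of $\Gamma$ is nonzero, this index is one.
\end{proof}

\begin{remark}
We do not treat non-uniform lattices. Cocompactness of $\Gamma$ is used, for example, in Lemma~\ref{cpt}, and that of $\Lambda$ in Lemma~\ref{short}.
\end{remark}

\end{document}
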